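\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}

\title{On topologically flat surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every surface bundle over a surface becomes topologically
flat when it is pulled back to a suitable finite unramified covering of
the base. We also give a criterion under which no covering is needed,
and deduce that the Atiyah--Kodaira surface is topologically flat.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about horizontal foliations on the total spaces $X$ of
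oriented fiber bundles with base $B$ and fiber $F$ closed oriented
surfaces, of genera $g\geq 2$ and $h\geq 2$. Such a bundle is determined
by its monodromy representation $\rho\colon\pi_1(B)\to\Gamma_h$ in the
mapping class group of $F$. It is called \emph{flat} if $\rho$ lifts to
the diffeomorphism group of $F$, and \emph{topologically flat} if $\rho$
lifts to the homeomorphism group. The second condition means that $X$
has a continuous foliation complementary to the fibers.

Kotschick~\cite{Ko} showed that $X$ is a complex surface of signature
zero exactly when $\rho$ has finite image. In that case he obtained the
complex structure from a flat structure, which exists by Kerckhoff's
solution of the Nielsen realisation problem~\cite{Ke}. All other
regularly fibered complex surfaces, such as those of Kodaira~\cite{Kod}
and Atiyah~\cite{At}, have infinite monodromy. For infinite groups there
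is no general realisation theorem: for large $h$ the group $\Gamma_h$
lifts neither to diffeomorphisms~\cite{Mo} nor to
homeomorphisms~\cite{Ma}.

Whether every surface bundle over a surface is flat, or at least
topologically flat, is a well known open problem, see~\cite{KM,BCS,MT}.
Kotschick and Morita~\cite{KM} proved that every bundle becomes flat
after fiber summing with a trivial bundle over a surface of high genus.
This operation gives the monodromy a large kernel, and so says nothing
about bundles with injective monodromy or about their coverings.
The Atiyah--Kodaira surface is such a bundle. Bestvina, Church and
Souto~\cite{BCS} showed that it has no smooth flat structure invariant
under its covering involution, and left open whether it has one at all.

We shall prove that \emph{every surface bundle over a surface is
topologically flat over some finite unramified covering of its base}
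(Theorem~\ref{t:virtual}). We shall also prove that many bundles with
injective monodromy, including the Atiyah--Kodaira surface, are
topologically flat as they stand (Theorem~\ref{t:flat} and
Corollary~\ref{c:AK}). We do not settle the smooth problem, nor do we
remove the covering in general.

There is only one equation to solve. Representatives for the monodromies
of standard generators of $\pi_1(B)$ satisfy the surface relation up to
an error which is isotopic to the identity. However, by the work of
Bowden, Hensel and Webb~\cite{BHW} such errors can have arbitrarily large
commutator length, so that the representatives have to be chosen with
care. In section~\ref{s:approx} we show that a homeomorphism which
respects a certain lamination is a limit of commutators of
homeomorphisms in prescribed isotopy classes. This allows one handle of
$B$ to make the error arbitrarily small. In section~\ref{s:crit} we use
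six more handles to remove a small error altogether.
Section~\ref{s:app} contains the theorems mentioned above.

\section{Approximate commutators}\label{s:approx}

In this section and the next we allow $F$ to be disconnected and to carry
a finite set $Z$ of marked points. This is needed only for reducible
monodromy, and on a first reading one can take $F$ connected and $Z$
empty. We fix a complete hyperbolic metric of finite area on
$F\setminus Z$. Homeomorphisms preserve the orientation, each component
and each point of $Z$, and isotopies fix $Z$. Definitions and hypotheses
apply to each component separately. Convergence is uniform convergence
on $F$, and $[x,w]=xwx^{-1}w^{-1}$. For the standard theory of
laminations, measured foliations and pseudo-Anosov maps we refer
to~\cite{CB,FLP,Iv}.

By a \emph{lamination} we mean the image under a homeomorphism of a
compact minimal geodesic lamination in $F\setminus Z$ whose complementary
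regions are discs or once-punctured discs. A pair of laminations is
\emph{taut} if the two are equal, or if both of the following hold:
\begin{itemize}
\item every common point has a chart in which one lamination is a union of
horizontal segments and the other a union of vertical segments,
\item in the universal covering of $F\setminus Z$, a leaf of one meets a
leaf of the other at most once.
\end{itemize}
Any two geodesic laminations of this kind form a taut pair. If they are
distinct, their crossing angles are bounded below, so the pair stays taut
when one of them is moved by a $C^1$--small diffeomorphism.

The following lemma is a version of the construction of Casson and
Bleiler~\cite[Chapter 6]{CB}.

\begin{lem}\label{l:taut}
Let $(\Lambda_1,\Lambda_2)$ and $(\Lambda_1',\Lambda_2')$ be taut pairs,
and let $\xi$ be a mapping class taking the isotopy class of $\Lambda_i$
to that of $\Lambda_i'$ for $i=1,2$. Then some representative of $\xi$
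maps $\Lambda_i$ onto $\Lambda_i'$ for $i=1,2$.
\end{lem}
\begin{proof}
If $\Lambda_1=\Lambda_2$ we may assume that all the laminations are
geodesic, and replace the second members of the pairs by an auxiliary
geodesic lamination and its straightened image. So let
$\Lambda_1\neq\Lambda_2$. We may also assume that $\xi$ is trivial.

In the universal covering, match the leaves of the two pairs by their
endpoints at infinity. By tautness two leaves meet if and only if their
endpoints link. This gives a homeomorphism from
$\Lambda_1\cap\Lambda_2$ to $\Lambda_1'\cap\Lambda_2'$ which preserves
the order of the crossings along every leaf. Cover the Cantor set
$\Lambda_1\cap\Lambda_2$ by finitely many small disjoint rectangles
bounded by leaves. The corresponding leaves of the second pair bound
disjoint rectangles with the same pattern of crossings, and our
homeomorphism extends over the rectangles as a product map.

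Outside the rectangles the laminations lie in finitely many disjoint bands
of parallel arcs, and we extend over these bands. What remains are discs
and once-punctured discs with corresponding boundaries, and we extend
over these as well. The result fixes the endpoints of all leaves, and so
is isotopic to the identity.
\end{proof}

A pseudo-Anosov class $\beta$ has a representative $P$ which is affine for
a singular flat structure on $F$. It stretches the leaves of the
horizontal foliation $\cH$ by a factor $\lambda>1$ and shrinks those of
the vertical foliation $\cV$ by the same factor. Let $Y$ be the set of
\emph{distinguished points}, meaning the singular points together with
the marked points. Let $\Lambda=\Lambda(\beta)$ be the geodesic
lamination corresponding to $\cV$. Its stabiliser in the mapping class
group is virtually cyclic.

Up to isotopy, $\Lambda$ is obtained from $\cV$ by opening up the leaves
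through $Y$ in the horizontal direction, and we position the flat
structure accordingly. Thus there is a continuous surjection
$\varphi\colon F\to F$ which fixes $Y$ and slides each horizontal leaf
monotonically along itself. It takes the leaves of $\Lambda$ to vertical
leaves, and each complementary region to the union of the vertical prongs
at a point of $Y$. It collapses the horizontal arcs crossing these
regions and is otherwise injective.

Note that the moves $(\alpha,\beta)\mapsto(\alpha\beta^{\pm1},\beta)$ and
$(\alpha,\beta)\mapsto(\alpha,\beta\alpha^{\pm1})$ do not change the
commutator $[\alpha,\beta]$. Here is the approximation result.

\begin{prop}\label{p:approx}
Let $\alpha$ and $\beta$ be mapping classes which generate a free group of
rank two, with $\beta$ pseudo-Anosov. After finitely many of the above
moves, $\beta$ is still pseudo-Anosov and the following holds. Let
$\Lambda=\Lambda(\beta)$, and let $L$ be the geodesic lamination in the
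class $\alpha\beta\alpha^{-1}\Lambda$. If $S$ is any representative of
$[\alpha,\beta]^{-1}$ with $S(L)=\Lambda$, then there are representatives
$A_n$ of $\alpha$ and $B_n$ of $\beta$ such that
\[
[A_n,B_n]\longrightarrow S^{-1}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: the choice of generators.} Let $\nu(\beta)$ be the total
number of points of $Y$. This is also the number of complementary regions
of $\Lambda(\beta)$. Among all pairs obtained by our moves whose second
member is pseudo-Anosov, choose one which maximises $\nu(\beta)$.

As $\beta$ and $\alpha\beta\alpha^{-1}$ have no common power, they have no
common invariant foliation. Hence there is a flat structure $q$ with
horizontal foliation in the class $\alpha\cH$ and vertical foliation in
the class $\cV$, and such a structure depends continuously on its two
foliations~\cite{GM}. For large $m$ the class $\alpha\beta^m$ is
pseudo-Anosov, and by the north--south dynamics of $\beta$ its invariant
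foliations converge projectively to $\alpha\cH$ and $\cV$. The number of
distinguished points of a flat structure is lower semicontinuous. Writing
$\nu(q)$ for this number, we obtain
\[
\nu(\alpha\beta^m)\geq\nu(q)\geq\nu(\beta).
\]
The second inequality holds because the complementary regions of
$\Lambda$ correspond to the components of the union of the vertical
leaves of $q$ through distinguished points.

Now $\alpha\beta^m$ is conjugate to the second member of the pair
$(\alpha\beta^{m-1},\beta\alpha\beta^{m-1})$. By maximality we therefore
have $\nu(q)=\nu(\beta)$, so that $q$ has no vertical saddle connections.
The lamination of $\alpha\cH$ also has $\nu(\beta)$ complementary
regions, so that $q$ has no horizontal saddle connections either. From
now on we can treat the components of $F$ one at a time.

\smallskip
\emph{Step 2: a representative of $\alpha\beta\alpha^{-1}$.} Call a
homeomorphism \emph{horizontal} if it fixes $Y$ and slides each
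horizontal leaf along itself. We claim that there are a horizontal
homeomorphism $k$ and a representative $a$ of $\alpha$ such that
\begin{equation}\label{eq:E}
E=a\,kP\,a^{-1}\quad\text{maps $\Lambda$ onto $L$.}
\end{equation}

Transport $P$, $\cH$ and $Y$ by some representative of $\alpha$, and call
the results $P'$, $\cH'$ and $Y'$. By Step 1 the horizontal foliation of
$q$ is isotopic to $\cH'$. Thus $\cV$ is isotopic to a foliation $\cK$
which is transverse to $\cH'$ and has $Y'$ as its set of distinguished
points. Put a complete hyperbolic metric of finite area on
$F\setminus Y'$, and straighten $\cK$, $P'\cK$ and $\cH'$ to geodesic
laminations $\Lambda_1$, $L_1$ and $\Lambda'$. Their complementary
regions are once-punctured ideal polygons, and the prongs straighten to
rays running from the punctures into the spikes. Let $\Lambda_1^+$ and
$L_1^+$ denote the first two laminations together with their rays. Viewed
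in $F\setminus Z$, the laminations $\Lambda_1$ and $L_1$ are isotopic to
$\Lambda$ and $L$, which are distinct.

We first isotope $\cH'$, relative to $Y'$, so that it becomes transverse
to both $\Lambda_1^+$ and $L_1^+$. Choose a short geodesic arc $\tau$
which crosses $\Lambda'$, misses $\Lambda_1^+\cup L_1^+$, and has its
endpoints on rays of $\Lambda'$. Take initial segments of all the rays of
$\Lambda'$ which end in the interior of $\tau$ and are long enough to
contain its endpoints. Cutting along $\tau$ and these segments gives the
straightened version of the usual decomposition of $\cH'$ into horizontal
rectangles. Each rectangle is now a convex polygon with two short sides on
$\tau$ and two long sides. A long side is either a geodesic segment, or
consists of two segments meeting at an ideal vertex.

As $\cK$ and $P'\cK$ are transverse to $\cH'$, the leaves of
$\Lambda_1^+$ and $L_1^+$ cross the rectangles in chords running from one
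long side to the other. Divide each rectangle by a geodesic joining its
short sides. Foliate each half by broken geodesics which, together with
the dividing geodesic and pieces of the short sides, bound an increasing
family of convex polygons. By convexity every chord crosses every leaf
exactly once. The endpoints of the leaves on the short sides can be
prescribed, and we match them up as they are matched in $\cH'$. The
resulting foliation is isotopic to $\cH'$, as required.

Undoing the isotopy, we may assume that $\Lambda_1^+$ and $L_1^+$ are
transverse to $\cH'$ itself. Then $P'\Lambda_1^+$ and $L_1^+$ are both
transverse to $\cH'$ and are isotopic relative to $Y'$. Corresponding
leaves therefore cross the same leaves of $\cH'$, in the same order, and
sliding along $\cH'$ defines a homeomorphism from $P'\Lambda_1^+$ onto
$L_1^+$. Extend it affinely over the complementary horizontal arcs. These
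arcs fill strips bounded by a leaf on one side and by rays on the other,
so the extension is continuous. We obtain a homeomorphism $k'$,
horizontal for $\cH'$, with $k'P'\Lambda_1=L_1$.

Finally, the pair $(\Lambda_1,L_1)$ is taut in $F\setminus Z$. Otherwise
two leaves would bound a bigon in the universal covering. They are
geodesics in $F\setminus Y'$, so the bigon would contain a point over
$Y'\setminus Z$, that is, a singularity of $\cH'$ of negative index. But
both sides of the bigon are transverse to $\cH'$. Its double is thus a
foliated sphere in which only the two corners can have positive index, and
each has index at most $1$. This contradicts the Euler--Poincar\'e
formula. By Lemma~\ref{l:taut} a homeomorphism isotopic to the identity
takes $(\Lambda_1,L_1)$ to $(\Lambda,L)$. Conjugating $k'P'$ by it
gives~\eqref{eq:E}.

\smallskip
\emph{Step 3: the approximation.} Let $S$ be as in the statement, and put
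$D=SE$. Then $D$ represents $\beta$ and preserves $\Lambda$. It is enough
to find representatives $h_n$ of powers of $\beta$, and $B_n$ of $\beta$,
with
\begin{equation}\label{eq:two}
B_n\longrightarrow D\qquad\text{and}\qquad
h_nB_nh_n^{-1}\longrightarrow kP .
\end{equation}
Indeed, multiplying $ah_n$ on the right by a suitable power of $B_n$ then
gives a representative $A_n$ of $\alpha$, and
$[A_n,B_n]\to ED^{-1}=S^{-1}$.

By changing $k$ in small neighbourhoods of the points of $Y$, we can
approximate it by horizontal homeomorphisms which are the identity near
$Y$. By a diagonal argument we may assume that $k$ itself has this
property.

Let $\varphi_n$ be obtained from $\varphi$ by multiplying its horizontal
displacement by $1-\lambda^{-2n}$. This is strictly monotone on horizontal
leaves, and so is a horizontal homeomorphism. Put $h_n=P^n\varphi_n$. The
distance between $h_n$ and $P^n\varphi$ is $O(\lambda^{-n})$.

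The maps $\varphi D$ and $P\varphi$ are homotopic. Lift them compatibly to
the metric completion of the flat universal covering of $F\setminus Z$.
There they are a bounded distance apart. As $D$ preserves $\Lambda$, they
take each leaf of $\Lambda$, and each complementary region, into the same
vertical leaf, which may be singular. Vertical leaves are convex, so
$\varphi D(x)$ and $P\varphi(x)$ are joined by a vertical path whose length
is bounded independently of $x$. Applying $P^n$, we see that the distance
between $h_nD$ and $Ph_n$ is $O(\lambda^{-n})$. Hence
\begin{equation}\label{eq:lim1}
h_nDh_n^{-1}\longrightarrow P .
\end{equation}

We claim that also
\begin{equation}\label{eq:lim2}
h_n^{-1}kh_n\longrightarrow 1 .
\end{equation}
If not, then for a subsequence there are points $x_n$ such that the
horizontal arc $I_n$ from $x_n$ to $h_n^{-1}kh_n(x_n)$ has length bounded
below. The arc $h_n(I_n)$ runs from $h_n(x_n)$ to $kh_n(x_n)$ and has
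bounded length, so the length of $\varphi_n(I_n)$ tends to zero. Thus
subarcs of the $I_n$ accumulate on an arc collapsed by $\varphi$, and there
are points $p_n\in I_n$ which converge to a point of a complementary
region of $\Lambda$.

The points $\varphi(p_n)$ lie in fixed initial segments of the vertical
prongs. Therefore $P^n\varphi(p_n)$ tends to $Y$, and so does $h_n(p_n)$.
For large $n$ the arc $h_n(I_n)$ thus contains a fixed point of $k$. This
is impossible, because an increasing map of a line has no fixed point
between a point that it moves and the image of that point.

By~\eqref{eq:lim1} and~\eqref{eq:lim2}, the homeomorphisms
$B_n=h_n^{-1}kh_nD$ satisfy~\eqref{eq:two}.
\end{proof}

\begin{rem}
That a homeomorphism in a pseudo-Anosov class shadows the affine one is
due to Handel~\cite{Ha}, and~\eqref{eq:lim1} is in the same spirit. It
would not suffice to know that $D$ and $E$ both have conjugates close to
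$P$, because in~\eqref{eq:two} a single conjugacy class has to come close
to both $D$ and $E$. This is possible because $D$ differs from $P$ in the
vertical direction, and $E$ in the horizontal one.
\end{rem}

\section{A flatness criterion}\label{s:crit}

To remove a small error we shall push it to infinity along the orbit of a
wandering disc, by the infinite product trick of Anderson~\cite{An}. The
following lemma provides the discs.

\begin{lem}\label{l:wander}
Let $y$ be a homeomorphism which is the identity near $Z$, let
$N\subset F\setminus Z$ be compact and nowhere dense, and let
$W_1,\ldots,W_l$ be nonempty open sets. Then $y$ can be changed, within its
isotopy class and neither on $N$ nor near $Z$, so that there are closed
discs $\Delta_j\subset W_j$ with the following property. The discs
$y^n(\Delta_j)$, for $n\geq0$ and $1\leq j\leq l$, are pairwise disjoint
and stay away from $Z$, and their diameters tend to zero.
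\end{lem}
\begin{proof}
By a \emph{sink} we mean a periodic orbit outside $N\cup Z$ near which the
return map is conjugate to a linear contraction. By Baire's theorem we can
choose points $p_j\in W_j$ whose forward orbits miss $N\cup Z$, and such
that $p_j$ lies in the basin of a sink whenever $W_j$ meets such a basin.

Suppose that some $p_j$ lies in no basin and has an $\omega$--limit point
outside $N$. This limit point is neither in $Z$ nor in a basin. Take a
small disc $Q$ around it whose boundary misses the orbit of $p_j$. We can
take $Q$ disjoint from $N\cup Z$, from the forward orbits of those $p_i$
which lie in basins, and from neighbourhoods of their sinks. Let $p'$ and
$p''$ be the first two visits of the orbit of $p_j$ to $Q$. Precompose $y$
with a homeomorphism supported in $Q$ which shrinks a subdisc containing
$p'$ and $p''$ into a tiny neighbourhood of $p'$. This can be done so that
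the return map of the subdisc is conjugate to a linear contraction. Now
one more of the $W_j$ meets a basin.

After at most $l$ such steps, every choice of points $p_j$ as above has
the property that each $p_j$ either lies in a basin, or has all its
$\omega$--limit points in $N$. Choose them non-periodic and on distinct
orbits. For the points of the first kind any sufficiently small discs
will do.

The forward orbits of the others are discrete in $F\setminus N$. Surround
their points by pairwise disjoint discs, with diameters tending to zero,
which miss $N$, a neighbourhood of $Z$, and the forward orbits of the
discs already chosen. In each of them choose a smaller disc around the
same point. Precompose $y$ with a contraction in each of the larger discs,
so strong that every smaller disc is mapped into the next one. The first
smaller disc on each orbit is the required $\Delta_j$.
\end{proof}

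Let $\cU$ be a union of closed discs around the points of $Z$, so small
that it is at positive distance from all geodesic laminations. Write the
relator of a standard presentation of $\pi_1(B)$ as
\begin{equation}\label{eq:r}
r=[a,b]\cdot R\cdot U_1U_2U_3\cdot V .
\end{equation}
Here each $U_i$ consists of two of the commutators, $V$ consists of two if
$Z\neq\emptyset$ and is empty otherwise, and $R$ consists of all the
remaining ones. Let $\Pi\subset\pi_1(B)$ be the subgroup generated by the
generators which do not occur in $R$.

\begin{prop}\label{p:crit}
Let $\rho$ be a homomorphism from $\pi_1(B)$ to the mapping class group of
$(F,Z)$. Suppose that, on each component, $\rho$ is injective on $\Pi$ and
$\rho(b)$ is pseudo-Anosov.
\begin{enumerate}
\item If $Z$ is empty, then $\rho$ lifts to the homeomorphism group of $F$.
\item In general the images of the generators have representatives, equal
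to the identity near $Z$, for which $r\cdot e_0=1$ with $e_0$ compactly
supported in $\cU\setminus Z$. The representatives occurring in $V$ can be
taken to be the identity on $\cU$, and to lie in any prescribed isotopy
classes relative to $\cU$ which are compatible with $\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
The first statement is a special case of the second. The group generated
by $\alpha=\rho(a)$ and $\beta=\rho(b)$ is free of rank two. After
changing $a$ and $b$ by moves which preserve their commutator, we may
assume that the conclusion of Proposition~\ref{p:approx} holds. We use the
same letter for a generator and for its representative. Write
$U_i=[y_i,z_i][x_i,w_i]$ and $S=RU_1U_2U_3V$.

\smallskip
\emph{Step 1: following a lamination through the relation.} Apply the
letters of $S$, one at a time and from the right, to the isotopy class of
$L$. This gives a sequence of isotopy classes of laminations which ends
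with that of $\Lambda$. We represent them by geodesic laminations, and ask
that each letter should map one member of the sequence onto the next.
Every generator occurs twice, so it has to map one specified pair of
laminations onto another. By Lemma~\ref{l:taut} this can be arranged, and
then $S(L)=\Lambda$.

Before choosing the representatives we move some of the laminations
slightly. Let $L_0,\ldots,L_4$ be the five members of the sequence
belonging to a commutator $[x_i,w_i]$. The requirements are
\[
x_i(L_2,L_3)=(L_1,L_4)\qquad\text{and}\qquad w_i(L_1,L_2)=(L_0,L_3).
\]
These five laminations are translates of $\Lambda$ by elements of
$\rho(\Pi)$. If $L_1=L_4$ or $L_0=L_3$ on some component, then a conjugate
of $w_i$ or of $x_i$ in $\Pi$ stabilises $\Lambda$ there. By injectivity it
has a common power with $b$, which is impossible in homology. So
$L_1\neq L_4$ and $L_0\neq L_3$, and all four pairs stay taut if $L_1$,
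$L_2$ and $L_3$ are moved by one $C^1$--small diffeomorphism $\psi_i$.

Let $N_i^0$ be the union of $L_2$, $L_3$ and, for each point of $Z$, a
geodesic ray joining that point to $L_2\cup L_3$. Put $N_i=\psi_i(N_i^0)$.
All components of $F\setminus N_i$ are open discs. We can choose the
$\psi_i$, equal to the identity near $Z$, so that
\begin{equation}\label{eq:triple}
N_1\cap N_2\cap N_3\subset\operatorname{int}\cU .
\end{equation}

To see this, choose them independently at random from a finite-dimensional
family for which $\psi_i^{-1}(p)$ has uniformly bounded density as $p$
ranges over $F\setminus\operatorname{int}\cU$. By the counting argument of
Birman and Series~\cite{BS}, a compact geodesic lamination can be covered
by $O(t^{-1-\epsilon})$ balls of radius $t$, for any $\epsilon>0$. So a
given ball of radius $t$ meets $N_i$ with probability $O(t^{1-\epsilon})$.
Covering $F\setminus\operatorname{int}\cU$ by $O(t^{-2})$ balls, we find
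that~\eqref{eq:triple} fails with probability $O(t^{1-3\epsilon})$ for all
$t>0$, that is, with probability zero.

Now choose the representatives by Lemma~\ref{l:taut}. None of the
laminations meets $\cU$. So we can take the representatives to be the
identity on $\cU$, and by inserting Dehn twists just outside $\cU$ we can
put those in $V$ into the prescribed classes relative to $\cU$.

\smallskip
\emph{Step 2: making room.} By~\eqref{eq:triple} and compactness, there
are open sets $O_1$, $O_2$, $O_3$ which together with
$\operatorname{int}\cU$ cover $F$, and such that $O_i$ is the union of the
interiors of finitely many closed discs lying in distinct components
$C_{ij}$ of $F\setminus N_i$.

Apply Lemma~\ref{l:wander} to $y_i$ and the open sets
$z_i^{-1}x_i(C_{ij})$, taking for $N$ the union of the two laminations on
which $y_i$ is prescribed. We obtain discs $\Delta_{ij}$. Then precompose
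$x_i$ with homeomorphisms compactly supported in the $C_{ij}$, so that it
maps the part of $O_i$ in $C_{ij}$ into $z_i(\Delta_{ij})$. These changes
do not affect the equation $S(L)=\Lambda$, and from now on $S$ is fixed.

Let $\mathcal C_i$ be the set of all values taken by the word $U_i$ on
representatives which are the identity near $Z$. We claim that
\begin{equation}\label{eq:absorb}
U_if\in\mathcal C_i\quad\text{for every homeomorphism $f$ compactly
supported in $O_i$.}
\end{equation}
Dropping the index, we have
\[
[x,w]\,f=f_1\,[x,f^{-1}w],\qquad\text{where } f_1=xfx^{-1}.
\]
Put $y'=zyz^{-1}$. The support of $f_1$ lies in finitely many discs whose
forward images under $y'$ are pairwise disjoint, stay away from $Z$, and
have diameters tending to zero. Therefore
\[
u=\prod_{n\geq0}y'^{\,n}f_1^{-1}y'^{-n}
\]
is a homeomorphism which is the identity near $Z$. It satisfies
$uy'u^{-1}=f_1^{-1}y'$, and so
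\[
[y,z]\,f_1=y\,(f_1^{-1}y')^{-1}=[y,uz].
\]
Thus $Uf=[y,uz][x,f^{-1}w]$. By the Alexander trick $f$ and $u$ are
isotopic to the identity. This proves~\eqref{eq:absorb}.

\smallskip
\emph{Step 3: solving the equation.} By the fragmentation theorem of
Edwards and Kirby~\cite{EK}, every homeomorphism sufficiently close to the
identity is a product $e_0e_3e_2e_1$, with $e_0$ compactly supported in
$\operatorname{int}\cU$ and $e_i$ compactly supported in $O_i$ for
$i=1,2,3$.

By Proposition~\ref{p:approx} we can choose representatives $a$ and $b$ for
which $[a,b]S$ is as close to the identity as we like. After a further
small change they are the identity near $Z$. Factoring the inverse of
$[a,b]S$, we obtain
\[
[a,b]\cdot R\cdot U_1U_2U_3\cdot V\cdot e_0\,v=1,
\qquad\text{where } v=e_3e_2e_1 .
\]
All the other factors are the identity near $Z$, and hence so is $e_0$.
Now
\[
U_1U_2U_3\,v=(U_1e_1)\cdot e_1^{-1}(U_2e_2)e_1\cdot
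(e_2e_1)^{-1}(U_3e_3)(e_2e_1).
\]
The $e_i$ are isotopic to the identity and equal to it near $Z$, so
conjugation by them preserves each $\mathcal C_j$.
By~\eqref{eq:absorb} the right hand side is a product $U_1'U_2'U_3'$ with
$U_i'\in\mathcal C_i$. Therefore
\[
[a,b]\cdot R\cdot U_1'U_2'U_3'\cdot v^{-1}(Ve_0)v=1 .
\]
Conjugating this equation by $v$ proves the proposition.
\end{proof}

\section{Applications}\label{s:app}

We return to bundles with closed connected fibers and no marked points.
The first part of Proposition~\ref{p:crit} gives:

\begin{thm}\label{t:flat}
Let $X$ be a surface bundle with injective monodromy over a surface $B$ of
genus at least $7$. If some nonseparating simple closed curve in $B$ has
pseudo-Anosov monodromy, then $X$ is topologically flat.
\end{thm}
\begin{proof}
Choose standard generators for $\pi_1(B)$ so that the given curve is the
generator $b$ in~\eqref{eq:r}, and apply Proposition~\ref{p:crit}.
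\end{proof}

This applies to every bundle over a base of genus at least $7$ for which
all nontrivial elements of $\pi_1(B)$ have pseudo-Anosov monodromy. Such
atoroidal bundles were constructed by Kent and Leininger~\cite{KL}.

It also applies to the classical regularly fibered surface of non-zero
signature. Let $C$ be a curve of genus $3$ with a fixed point free
holomorphic involution $\iota$, and let $p\colon B\to C$ be the covering
with group $H_1(C;\Z/2)$. The Atiyah--Kodaira surface is the double
covering of $B\times C$ branched along the graphs of $p$ and
$\iota\circ p$. It fibers over $B$ with $g=129$ and $h=6$.

\begin{cor}\label{c:AK}
The Atiyah--Kodaira surface is topologically flat as a bundle over $B$.
\end{cor}
\begin{proof}
Let $C_0=C/\iota$. A fiber $F$ is a fourfold covering of $C_0$ branched
over a single point $x$, and all preimages of $x$ are ramified. The
monodromy of $\gamma\in\pi_1(B)$ covers the mapping class of $(C_0,x)$
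obtained by pushing $x$ along the image of $\gamma$. The point pushing
group $\pi_1(C_0)$ acts freely on the Teichm\"uller space of $(C_0,x)$,
which embeds equivariantly in that of $F$. So $\rho$ is injective.

By Kra's theorem~\cite{Kr}, pushing along a curve which fills $C_0$ is
pseudo-Anosov. The lift to $F$ is then pseudo-Anosov as well, because the
lifted foliations have no one-pronged singularities. It remains to find a
nonseparating simple closed curve in $B$ whose image fills $C_0$.

The measured laminations pulled back from $C_0$ form a closed subset of
positive codimension among those of $B$. Let $\mu$ be a filling and
uniquely ergodic one outside this subset. It has positive intersection
number with every non-zero pulled back lamination. By compactness, so does
every curve projectively close to $\mu$, and the image of such a curve
fills $C_0$. As nonseparating simple closed curves are projectively dense,
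Theorem~\ref{t:flat} applies.
\end{proof}

We now drop all assumptions on the monodromy.

\begin{thm}\label{t:virtual}
Let $X$ be a surface bundle over a surface $B$, with the genera of the base
and of the fiber at least $2$. Then there is a finite unramified covering
of $B$ over which the pullback of $X$ is topologically flat.

Equivalently, every homomorphism from $\pi_1(B)$ to $\Gamma_h$ lifts, on a
subgroup of finite index, to the homeomorphism group of $F$.
\end{thm}
\begin{proof}
Passing to a finite covering, we may assume that the monodromy acts
trivially on $H_1(F;\Z/3)$. By Ivanov's structure theory~\cite{Iv} there is
then a possibly empty system of disjoint, essential, pairwise non-isotopic
curves in $F$ with the following properties. The monodromy preserves each
curve and each of its sides. The group induced on each complementary piece
is trivial, or infinite cyclic, or contains two pseudo-Anosov classes with
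no common invariant lamination. We call the pieces of the last kind
\emph{large}.

Choose disjoint annuli around the curves, and take the pieces to be the
components of their complement. Let $\overline F$ be the disjoint union of
the large pieces, with each boundary circle collapsed to a point, and let
$Z$ be the set of these points. If there are no large pieces, the
construction in the fourth paragraph of this proof already gives a lift.
So assume that there are some.

The group $\pi_1(B)$ acts non-elementarily on the curve complex of each
large piece. By a theorem of Taylor and Tiozzo~\cite{TT}, two independent
long random elements generate, with probability tending to one, a free
group $H$ of rank two whose orbit maps to these finitely many complexes are
quasi-isometric embeddings. Every nontrivial element of $H$ is then
pseudo-Anosov on every large piece. The convex core of the covering of $B$
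corresponding to $H$ has finite coverings of arbitrarily large genus, and
by Scott's theorem~\cite{Sc} each of these embeds in a finite covering of
$B$. After replacing $B$ by such a covering, we can write its relator in
the form~\eqref{eq:r} with $\Pi\subset H$. Proposition~\ref{p:crit} now
applies to $(\overline F,Z)$, and gives representatives on the large
pieces which are the identity near the boundary.

We extend these to $F$. On a piece with trivial monodromy we use the
identity. On a piece with cyclic monodromy we use powers of one fixed
homeomorphism which is the identity near the boundary. On each annulus we
use powers of one fixed Dehn twist. Two mapping classes which agree on all
the pieces differ by twists along the curves, so we can choose the
exponents to obtain the classes prescribed by $\rho$. On the annuli and on
the pieces which are not large the representatives commute, so the
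relation holds there.

For the four generators $v_1,\ldots,v_4$ occurring in $V$, we use the
freedom in Proposition~\ref{p:crit} to make the exponent zero on every
annulus which borders a large piece. Let $\cA$ be the union of these
annuli, each enlarged by the adjoining collars coming from
$\cU\setminus Z$. Then the $v_j$ are the identity on $\cA$, and on $F$ we
have $r\cdot e_0=1$ with $e_0$ compactly supported in the interior of
$\cA$. As the relation holds in $\Gamma_h$, the homeomorphism $e_0$ is
isotopic to the identity in $F$. Twists along distinct curves of the
system are independent, so $e_0$ is also compactly isotopic to the
identity in $\cA$.

The identity component of the group of compactly supported homeomorphisms
of an open annulus is perfect, by~\cite{EK} and~\cite{An}. Moreover, a
radial shift displaces any compact subannulus from itself as many times as
we like. By a theorem of Burago, Ivanov and
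Polterovich~\cite[Theorem 2.2]{BIP}, it follows that every element of this
group is a product of two commutators. Write $e_0=[f_1,f_2][f_3,f_4]$,
with the $f_j$ compactly supported and isotopic to the identity in $\cA$.
They commute with the $v_j$, so that
\[
[v_1f_1,v_2f_2]\,[v_3f_3,v_4f_4]=Ve_0 .
\]
Replacing $v_j$ by $v_jf_j$ gives representatives which satisfy the
relation.
\end{proof}

\begin{cor}
Every regularly fibered complex surface, with base and fiber of genera at
least $2$, has a finite unramified covering which is regularly fibered
with the same fiber and is topologically flat.
\end{cor}

Thus the flat structures which exist in the case of zero signature
in~\cite{Ko} have continuous analogues for all regularly fibered surfaces,
at the price of a finite covering.

Finally, we point out where our arguments stop short of the full problem.
The covering in Theorem~\ref{t:virtual} is used to find a simple closed
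curve with pseudo-Anosov monodromy, and a sufficient supply of handles. A
bundle with irreducible monodromy need not contain such a curve, so
removing the covering would require a substitute for
Proposition~\ref{p:approx}. As for differentiability, the infinite product
in the proof of~\eqref{eq:absorb} is in general not differentiable at the
points where its factors accumulate. We do not know whether the bundles in
Theorems~\ref{t:flat} and~\ref{t:virtual} are smoothly flat.

\end{document}
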